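\documentclass[a4paper]{amsart}
\usepackage{mathpazo}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathscr A}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sO}{\mathscr O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
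\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\textbf{#1}\par\nopagebreak\smallskip}

\title{Holonomy and decomposition of log Fano pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every log Fano pair has a finite crepant cover which is a product of irreducible compact Hermitian symmetric spaces and of pairs whose tangent sheaf has no reduction to a proper reductive subgroup. For a K-semistable $\Q$-Fano variety, all Schur powers of the tangent sheaf of a factor of the second kind are stable. For a Kähler-Einstein pair with arbitrary rational coefficients, the product is isometric and these factors have full unitary holonomy. We also prove a de Rham theorem for arbitrary conic Kähler metrics on log Fano pairs, and we extend the theorem of Hwang and Mok on irreducible $G$-structures to klt pairs.
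\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two classical theorems describe a Kähler-Einstein Fano manifold. By de Rham's, it is a product of manifolds with irreducible holonomy. By Berger's, each factor either is a Hermitian symmetric space of rank at least two or has holonomy $\mathrm U(n)$. In the second case the tangent bundle is stable, and so is each of its Schur powers.

On a singular variety the metric is incomplete, and de Rham's theorem no longer applies. Druel, Guenancia and P\u{a}un \cite[Theorem~A]{DGP} proved nevertheless that a Kähler-Einstein $\Q$-Fano variety has polystable tangent sheaf, and that some quasi-étale cover is an isometric product of varieties with stable tangent sheaf. The hypotheses have since been weakened. Höring \cite{Hor} showed that on a variety of Fano type, any splitting of the tangent sheaf comes from a product structure on a quasi-étale cover. Xu and Zhuang \cite{XZ} obtained polystability, and the corresponding product structure, for K-semistable $\Q$-Fano varieties. Dailly proved polystability for Kähler-Einstein log Fano pairs with standard coefficients \cite{Dai1}. He also gave a holonomy decomposition for canonical varieties with $-K_X$ semipositive, in which the positively curved factors are described as hereditarily rationally connected \cite[Theorem~D]{Dai2}. For holonomy in zero and negative curvature, see \cite{GGK,GrP}.

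The purpose of this paper is to supply the counterpart of Berger's theorem, and to do so for pairs with arbitrary rational coefficients. It turns out that the dichotomy requires neither a metric nor a stability condition.

We call a finite crepant cover of $(X,\Delta)$ \emph{admissible} if, in codimension one, it ramifies only over components of $\Delta$ with coefficient $\frac12$, and only to order two. If no coefficient equals $\frac12$, for instance if $\Delta=0$, this means quasi-étale. We call a pair \emph{primitive} if its tangent sheaf has no reduction of structure group to a proper reductive subgroup of $\GL_n(\C)$. Precise definitions are in \S\ref{setup}.

\begin{bigthm}\label{thmA}
Let $(X,\Delta)$ be a log Fano pair. There exist an admissible cover $f\colon(Y,\Delta_Y)\to(X,\Delta)$ and a decomposition
$$(Y,\Delta_Y)\simeq\prod_{i\in I}(Y_i,\Delta_i)$$
into log Fano pairs, each of exactly one of the following types.
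\begin{enumerate}
\item[(S)] $\Delta_i=0$ and $Y_i$ is an irreducible Hermitian symmetric space of compact type and of rank at least two.
\item[(P)] $(Y_i,\Delta_i)$ is primitive, and all Schur powers of its tangent sheaf are indecomposable on every adapted cover.
\end{enumerate}
Moreover, the following hold.
\begin{enumerate}
\item[$(i)$] Assume that the tangent sheaf of $(X,\Delta)$ is polystable with respect to $c_1(X,\Delta)$, as is the case when $\Delta=0$ and $X$ is K-semistable. Then all the Schur powers in {\rm(P)} are stable with respect to $c_1(Y_i,\Delta_i)$.
\item[$(ii)$] If $\om$ is a Kähler-Einstein metric on $(X,\Delta)$, then $f^*\om=\sum\mathrm{pr}_i^*\om_i$, where $\om_i$ is a Kähler-Einstein metric on $(Y_i,\Delta_i)$. It is symmetric in case {\rm(S)} and has holonomy $\mathrm U(\dim Y_i)$ in case {\rm(P)}.
\end{enumerate}
\end{bigthm}

An isometric splitting exists even without the Einstein equation. When $\Delta=0$, the next theorem applies to every Kähler metric on $X_\reg$, with no condition on its curvature or on its behaviour near the singularities.

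\begin{bigthm}\label{thmB}
Let $\om$ be a conic Kähler metric on a log Fano pair $(X,\Delta)$. There is an admissible cover $f\colon(Y,\Delta_Y)\to(X,\Delta)$ which splits isometrically,
$$(Y,\Delta_Y,f^*\om)\simeq\prod_{i\in I}(Y_i,\Delta_i,\om_i),$$
in such a way that for each $i$, either $\om_i$ has holonomy $\mathrm U(\dim Y_i)$, or $(Y_i,\Delta_i)$ is of type {\rm(S)} and $\om_i$ is a symmetric metric.
\end{bigthm}

The symmetric factors are recognized by the following statement. For smooth $X$ and $\Delta=0$ it is the theorem of Hwang and Mok \cite{HM} on uniruled manifolds, which was preceded by the Kähler-Einstein case \cite{KO}.

\begin{bigthm}\label{thmC}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$ such that $K_X+\Delta$ is not pseudo-effective. Assume that it carries a $G$-structure, where $G\subsetneq\GL_n(\C)$ is reductive and its identity component acts irreducibly on $\C^n$. Then there is a Galois admissible cover $(S,0)\to(X,\Delta)$, with $S$ of type {\rm(S)}, on which the structure reduces to a standard one.
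\end{bigthm}

\subsection*{Strategy of proof}

Theorems~\ref{thmA} and~\ref{thmB} follow from a classification of all reductive $G$-structures on log Fano pairs, Theorem~\ref{splitting}. There are three steps.

\medskip
$\bullet$ We first study a $G$-structure along the boundary. Each component of $\Delta$ produces a pseudo-reflection in $G$, and this is what keeps the boundaries of our covers effective. A residue computation then shows that $K_X+\Delta$ has degree zero unless the first prolongation of $\mathrm{Lie}\,G$ has non-zero trace. Among irreducible groups, the classification of Cartan and Kobayashi-Nagano leaves only $\GL_n$ and those attached to Hermitian symmetric spaces.

\medskip
$\bullet$ In the symmetric case there is a Cartan connection. The idea of deducing homogeneity from the flatness of all holomorphic connections is taken from Biswas and McKay \cite{BiM}, who use rational curves on a manifold. Free rational curves are now available on klt Fano varieties \cite{Xu}, but we argue with slopes, after removing the boundary by means of a conic bundle. Applied to the fibres of a Mori fibre space, this gives Theorem~\ref{thmC}.

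\medskip
$\bullet$ For general $G$, the splitting theorems of \cite{DGP,Hor} integrate the isotypic decomposition of $\C^n$. The residue computation, applied to slices of the product, shows that the identity component of $G$ splits as well.

\subsection*{Some remarks about the statements}\,

\medskip
$\bullet$ The algebraic part of Theorem~\ref{thmA}, as well as Theorem~\ref{thmB}, holds beyond the Fano case. It suffices that $-(K_X+\Delta)$ be nef and big, or that the tangent sheaf be polystable of positive slope for some polarization; see Theorem~\ref{algebraic} and \S\ref{proofB}.

\medskip
$\bullet$ Polystability is an input in Theorem~\ref{thmA}$(i)$ and is not reproved here. It is provided by \cite[Theorem~1.1]{XZ} for K-semistable varieties, and by \cite{Dai1} for Kähler-Einstein pairs with standard coefficients. Item $(ii)$ does not use it.

\medskip
$\bullet$ The sheaf $S^{[2]}T$ is decomposable on a product and on a space of type (S). Hence, if $X$ is K-semistable and $X_\reg$ is simply connected, stability of $S^{[2]}T_X$ implies that of all Schur powers.

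\medskip
$\bullet$ Ramification cannot be avoided: if $Q\subset\PP^n$ is a smooth quadric, then $(\PP^n,\frac12Q)$ is doubly covered by the $n$-dimensional quadric. Also, uniruledness does not suffice in Theorem~\ref{thmC}. If $E$ is the elliptic curve with an automorphism of order $6$, then $E^3/\mu_6$ is klt and uniruled, and its smooth locus has a conformal structure and an infinite fundamental group.

\section{Reductive structures on pairs}

\subsection{Set-up}\label{setup}

\subsubsection{Notation}
A \emph{pair} $(X,\Delta)$ is always a complex projective klt pair, with $\Delta$ an effective $\Q$-divisor. It is \emph{log Fano} if $c_1(X,\Delta):=-(K_X+\Delta)$ is ample, and $X$ is then said to be of Fano type. We set
$$n:=\dim X,\qquad V:=\C^n,\qquad X^\circ:=X_\reg\setminus\Supp\Delta.$$
A Zariski open set is \emph{big} if its complement has codimension at least two. Holomorphic sections of a reflexive algebraic sheaf over a big open subset of $X$ extend to $X$, and are therefore algebraic. Reductive groups may be disconnected, and $G^\circ$ denotes the identity component of $G$.

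\begin{dfn}
A finite surjective morphism $f\colon Y\to X$ from a normal variety is an \emph{admissible cover} of $(X,\Delta)$ if every ramification divisor has index two and lies over a component of $\Delta$ with coefficient $\frac12$. We define $\Delta_Y$ by $K_Y+\Delta_Y=f^*(K_X+\Delta)$.
\end{dfn}

The divisor $\Delta_Y$ is effective and $(Y,\Delta_Y)$ is klt \cite[Prop.~5.20]{KM}. Compositions and products of admissible covers are admissible.

Let $D\subset X$ be any prime divisor, and let $1-\beta\in[0,1)$ be its coefficient in $\Delta$. At a general point of $D$, choose coordinates with $D=\{z_1=0\}$, and consider the multivalued \emph{cone frame}
$$e=(e_1,\dots,e_n):=(z_1^{1-\beta}\partial_1,\partial_2,\dots,\partial_n).$$
Let $\om_\beta$ be the metric for which $e$ is unitary. Its quasi-isometry class does not depend on the coordinates. Since $z^{1/2}\partial_z=\frac12\partial_t$ for $z=t^2$, the notions below are compatible with admissible covers.

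\begin{dfn}
A \emph{conic Kähler metric} on $(X,\Delta)$ is a Kähler metric on a dense Zariski open subset of $X^\circ$ which is quasi-isometric to $\om_\beta$ near the general point of every prime divisor.
\end{dfn}

Kähler-Einstein metrics on log Fano pairs are understood in the sense of \cite{BBEGZ}. They are smooth on $X^\circ$, and conic by \cite[\S6]{GP}.

\subsubsection{Bounded tensors and $G$-structures}
Let $M$ be an affine $\GL(V)$-variety. An \emph{$M$-valued tensor} is an equivariant holomorphic map $\sigma$ from the frame bundle of a dense Zariski open subset of $X^\circ$ to $M$. It is \emph{bounded} if $\sigma(e)$ stays in a compact subset of $M$ near the general point of every prime divisor. Embed $M$ as a closed subvariety of a $\GL(V)$-module. Riemann's extension theorems then show that a bounded tensor extends to $X^\circ$ and is meromorphic along $\Delta$, so it is algebraic. Bounded functions are constant.

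\begin{rem}\label{constancy}
On a product of two pairs, a bounded tensor built from $\mathrm{pr}_1^*T_{X_1}$ alone is the pull-back of a bounded tensor on $(X_1,\Delta_1)$. Indeed, its restriction to a general slice $\{x_1\}\times X_2$ is given by bounded functions, which are constant.
\end{rem}

Recall that $\GL(V)/G$ is affine if and only if $G$ is reductive.

\begin{dfn}
Let $G\subset\GL(V)$ be reductive. A \emph{$G$-structure on $(X,\Delta)$} is a holomorphic principal $G$-subbundle $P$ of the frame bundle of $X^\circ$ whose associated $\GL(V)/G$-valued tensor is bounded. The pair is \emph{primitive} if it has no $G$-structure with $G\ne\GL(V)$.
\end{dfn}

Boundedness means that near the general point of each divisor, every fibre of $P$ contains a frame $e\cdot g$ with $g$ in a fixed compact subset of $\GL(V)$. It is enough to define $P$ over a dense Zariski open set. If $\Delta=0$, we recover the usual notion of a $G$-structure on $X_\reg$.

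\subsubsection{The tangent sheaf}
A finite surjective morphism $\pi\colon Z\to X$ from a normal variety is an \emph{adapted cover} if $\pi^*\Delta$ is integral. The \emph{tangent sheaf} $T_{X,\Delta,\pi}\subset\pi^{[*]}T_X$ is the reflexive subsheaf generated in codimension one by the pulled-back cone frames. For $\Delta=0$ one may take $\pi=\mathrm{id}$ and get $T_X$. The \emph{Schur powers} are the reflexive sheaves $S^{[\lambda]}T_{X,\Delta,\pi}$ attached to the irreducible $\GL(V)$-modules $S^\lambda V$.

Given an ample $H$ on $X$, slopes on $Z$ are taken with respect to $\pi^*H$. We use the following standard properties of reflexive sheaves on normal projective varieties, see \cite[Ch.~3 and~7]{HL} and \cite{BK}. The maximal slope is additive under reflexive tensor products. Schur powers of a polystable sheaf are polystable. A sheaf is polystable if and only if its reflexive pull-back by a finite cover is. In particular, polystability of $T_{X,\Delta,\pi}$ does not depend on $\pi$.

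Our decomposition results hold under either of the following assumptions.

\begin{assumption}\label{A1}
The divisor $-(K_X+\Delta)$ is nef and big.
\end{assumption}

\begin{assumption}\label{A2}
The tangent sheaf of $(X,\Delta)$ is polystable of positive slope with respect to some ample divisor $H$.
\end{assumption}

Each of them implies that $(K_X+\Delta)\cdot H^{n-1}<0$ for some ample $H$. The first implies that $X$ is of Fano type.

\begin{lem}\label{inherit}
The log Fano condition and each of the two assumptions pass to admissible covers, and from a product of pairs to its factors. In Assumption~\ref{A2}, the polarizations are obtained by pull-back and restriction.
\end{lem}

\begin{proof}
For covers, use crepancy and the equality $T_{Y,\Delta_Y,\pi}=T_{X,\Delta,f\circ\pi}$. For factors, ampleness and Assumption~\ref{A1} are inherited by restriction to a general slice.

Suppose that $X=X_1\times X_2$ satisfies Assumption~\ref{A2}. All non-zero torsion-free quotients of $T_X$ have positive degree, because $T_{X,\Delta,\pi}\subset\pi^{[*]}T_X$ has full rank. So $X$ has no non-zero reflexive one-form, $\mathrm{Pic}^\circ(X)=0$, and $H=\mathrm{pr}_1^*H_1+\mathrm{pr}_2^*H_2$. Work on a product of adapted covers. Pull-back by $\mathrm{pr}_i$ multiplies slopes by a positive constant, and the pull-back of the tangent sheaf of $(X_i,\Delta_i)$ is polystable of positive slope. Hence this tangent sheaf is semistable of positive slope. A saturated subsheaf with the same slope pulls back to a direct summand, so it is a direct summand by restriction to a general slice.
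\end{proof}

\subsection{Behaviour along the boundary}

Let $P$ be a $G$-structure on $(X,\Delta)$. Let $D$ be a component of $\Delta$, write $\beta=a/N$ with $0<a<N$, and set $z_1=t^N$ near a general point of $D$. On this cover the frame $e$ is single-valued, and $e_1=\frac1Nt^{1-a}\partial_t$.

\begin{lem}\label{reflection}
There is a holomorphic $\GL(V)$-valued map $g$, defined across $t=0$, such that $e\cdot g$ is a section of $P$ for $t\neq0$. Moreover, $G$ contains an element $\rho$ conjugate in $\GL(V)$ to
$$r:=\mathrm{diag}\big(\exp(-2\pi i\beta),1,\dots,1\big)$$
with the following property: for each normal subgroup $G'\subset G$ of finite index, the monodromy of $P/G'\to X^\circ$ around $D$ is the class of $\rho$.
\end{lem}

\begin{proof}
The bounded map $\sigma(e)$ to the affine variety $\GL(V)/G$ extends across $t=0$. Let $g$ be a local lift to $\GL(V)$, and set $u:=e\cdot g$ and $\zeta:=\exp(2\pi i/N)$. Omitting the other coordinates, we have
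$$u(\zeta t)=u(t)\cdot h(t),\qquad h(t):=g(t)^{-1}\,r\,g(\zeta t).$$
The map $h$ takes values in $G$ for $t\ne0$, hence everywhere, and its class in $G/G^\circ$ is constant. Take $\rho:=h(0)$.
\end{proof}

\subsection{The first prolongation}

The first prolongation of a Lie algebra $\fg\subset\gl(V)$ is
$$\fg^{(1)}:=(V^*\otimes\fg)\cap(S^2V^*\otimes V).$$
It is the kernel of the antisymmetrization $\delta\colon V^*\otimes\fg\to\Lambda^2V^*\otimes V$. We write $\tr\fg^{(1)}\subset V^*$ for its image under $\mathrm{id}\otimes\tr$.

\begin{prp}\label{trace}
Let $P$ be a $G$-structure on $(X,\Delta)$, and let $\fg:=\mathrm{Lie}\,G$. If $\tr\fg^{(1)}=0$, there is a big open set $U\subset X_\reg$ such that $(K_X+\Delta)\cdot C=0$ for every complete curve $C\subset U$ not contained in $\Supp\Delta$.
\end{prp}

\begin{proof}
Choose a $G$-invariant complement of the image of $\delta$. Locally on $X^\circ$, the bundle $P$ has holomorphic connections whose torsion lies in this complement. Two of them differ by a $\fg^{(1)}$-valued function, so they induce the same connection on $\det T_{X^\circ}$. We obtain a global holomorphic connection $\nabla$ on that line bundle.

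Near a general point of a component $D$ of $\Delta$, take the frame $u=e\cdot g$ of Lemma~\ref{reflection}. The fields $e_j$ commute, so the connection for which $u$ is parallel has torsion $O(|t|^{1-a})$ in the frame $u$. We normalize it by adding a $\fg$-valued form $\alpha$ which is a fixed linear function of this torsion. Thus $\alpha(e_j)=O(|t|^{1-a})$ for all $j$, and
$$\tr\alpha=O(|t|)\,\frac{dz_1}{z_1}+\sum_{j\ge2}O(|t|^{1-a})\,dz_j.$$
The form $d\log\det g$ satisfies the same estimate. In the frame $\partial_1\wedge\dots\wedge\partial_n$, the connection form of $\nabla$ is
$$\big(\tr\alpha-d\log\det g\big)-(1-\beta)\frac{dz_1}{z_1}.$$
The term in parentheses is therefore single-valued in $z$. Its coefficients are $o(|z_1|^{-1})$, so it extends holomorphically across $D$.

Hence, on a big open set $U$, the connection $\nabla$ is logarithmic, with residue $-(1-\beta)$ along $D$. The residue theorem on the normalization of $C$ gives $-K_X\cdot C=\Delta\cdot C$.
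\end{proof}

We say that $\fg$ is of \emph{symmetric type} if $\wh\fg:=V\oplus\fg\oplus\fg^{(1)}$ is the simple graded Lie algebra $\fg_{-1}\oplus\fg_0\oplus\fg_1$ attached to an irreducible compact Hermitian symmetric space $S$ of rank at least two. In that case $V$ is irreducible, the Killing form identifies $\fg_1$ with $V^*$, and $[\fg_1,\fg_{-1}]=\fg_0$. Moreover, the closed orbit in $\PP(V)$ is a proper subvariety cut out by quadrics, so $S^2V$ is reducible.

The classification of Cartan and Kobayashi-Nagano \cite{KNa} (see also \cite{MS}) reads as follows. \emph{If $\fg\subset\gl(V)$ is irreducible and $\fg^{(1)}\ne0$, then $\fg$ is of symmetric type or is one of $\gl(V)$, $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$, $\mathfrak{csp}(V)$, with $n\geq4$ in the last two cases. Furthermore $\mathfrak{csp}(V)^{(1)}=\mathfrak{sp}(V)^{(1)}$ for $n\ge4$.}

\begin{lem}\label{algebra}
Let $\fg\subset\gl(V)$ be the Lie algebra of a reductive group.
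\begin{enumerate}
\item[$(i)$] Assume that $V$ is an isotypic $\fg$-module, and let $\fh\subset\fg$ be an ideal with $\tr\fh^{(1)}\neq0$. Then $\fh=\fg$, and $\fg$ is either $\gl(V)$ or of symmetric type.
\item[$(ii)$] If $\fg$ is of symmetric type and is normalized by a conjugate $\rho$ of $\mathrm{diag}(c,1,\dots,1)$, then $c=\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Write $V=W_1\oplus\dots\oplus W_m$ with isomorphic irreducible summands. Each of them is a faithful module. Let $s\in\fg^{(1)}$. For $v\in W_j$ and $w\in W_k$ with $j\ne k$, we have $s(v,w)\in W_j\cap W_k=0$. If $m\ge2$, faithfulness gives $s(v,\cdot)=0$, so $\fg^{(1)}=0$. Therefore $m=1$, and since $\tr\fg^{(1)}\neq0$, the classification leaves only the two stated cases.

The proper ideals of $\gl(V)$ are $0$, $\mathfrak{sl}(V)$ and, if $n\ge2$, the scalars. The latter have zero prolongation by the above, so none of them can be $\fh$. In the symmetric case, $\fh^{(1)}$ is a non-zero $\fg$-submodule of $\fg_1$. Hence $\fh^{(1)}=\fg_1$ and $\fh\supset[\fg_1,\fg_{-1}]=\fg$.

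$(ii)$ This is a well-known argument. Assume $c\neq\pm1$, and write $V=L\oplus W$, where $L$ is the $c$-eigenline and $W$ the fixed hyperplane. Then $\Hom(L,W)$, $\Hom(W,L)$ and $\gl(L)\oplus\gl(W)$ are distinct eigenspaces of $\mathrm{Ad}\,\rho$, so $\fg$ is the sum of its intersections with them. Write the first two intersections as $\Hom(L,W')$ and $\Hom(W/W'',L)$. The subspaces $L\oplus W'$ and $W''$ are $\fg$-invariant, so $W'=W$ and $W''=0$. It follows that $\fg\supset\mathfrak{sl}(V)$, a contradiction.
\end{proof}

\section{Irreducible structures}

This section proves Theorem~\ref{thmC}. By Lemmas~\ref{reflection} and~\ref{algebra}$(ii)$, a pair carrying a structure of symmetric type has $\Delta=\frac12D$, with $D$ reduced and possibly zero. For such a boundary, let $U$ be a big open set on which $X$ and $D$ are smooth. We denote by $\cU$ the square root stack of $D|_U$, that is, the orbifold with charts $t^2=z_1$ along $D$.

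\subsection{Holomorphic connections}

We need two facts about a variety $Z$ of Fano type. First, every non-zero torsion-free quotient of $T_Z$ has positive degree for every ample polarization; see \cite[Prop.~2.15]{Hor}, which rests on \cite{Ou,JLR}. Second, $\pi_1(Z_\reg)$ is finite \cite[Theorem~2]{Bra}.

\begin{prp}\label{flat}
Let $(X,\frac12D)$ be a log Fano pair with $D$ reduced, and let $\sE$ be an algebraic vector bundle on $\cU$ with a holomorphic connection. Then the connection is flat, its monodromy is finite, and every global holomorphic section of $\sE$ is parallel.
\end{prp}

\begin{proof}
We first treat varieties without boundary, and then reduce to them.

\step{Step 1. Varieties of Fano type.}
Let $Z$ be of Fano type, and let $\sF$ be an algebraic vector bundle with a holomorphic connection on a big open subset of $Z_\reg$. Extend $\sF$ to a reflexive sheaf, fix a polarization, and let $\sF_1$ be the maximal destabilizing subsheaf. Since $\mu_{\max}(\Omega^{[1]}_Z)<0$, the second fundamental form
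$$\sF_1\to\big((\sF/\sF_1)\otimes\Omega_Z^1\big)^{**}$$
vanishes. Thus both $\sF_1$ and $\sF$ have a connection on a general complete intersection curve, and so have degree zero. Consequently $\sF$ is semistable. The curvature $\sF\to(\sF\otimes\Omega^2_Z)^{**}$ now vanishes by the same slope comparison. The monodromy is finite because $\pi_1(Z_\reg)$ is.

\step{Step 2. A conic bundle.}
Replace $X$ by a small $\Q$-factorialization, which does not change $U$, and choose $\Theta\ge0$ such that $(X,\frac12D+\Theta)$ is log Fano. Consider
$$p\colon W:=\mathrm{Proj}_X\bigoplus_{m\ge0}\bigoplus_{k=0}^m\sO_X(kD)\longrightarrow X.$$
Locally over $X$, this is a quasi-étale cyclic quotient of $X'\times\PP^1$, where $X'$ is the index one cover of $D$. It has two disjoint sections $\Sigma_0$ and $\Sigma_\infty$. They are $\Q$-Cartier and $p$-ample, and with a suitable labelling
$$\Sigma_\infty\sim\Sigma_0+p^*D,\qquad K_W+\Sigma_0+\Sigma_\infty\sim_\Q p^*K_X.$$
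Set $B:=p^*(\frac12D+\Theta)+(1-\ep)(\Sigma_0+\Sigma_\infty)$, with $\ep>0$ small and rational. The local description shows that $(W,B)$ is klt, and
$$-(K_W+B)\sim_\Q-p^*(K_X+\tfrac12D+\Theta)+\ep(\Sigma_0+\Sigma_\infty)$$
is ample.

Let $q\colon Z\to W$ be the normal double cover branched along the reduced divisor $R:=p^*D+\Sigma_0+\Sigma_\infty\sim2\Sigma_\infty$. As $B\ge\frac12R$, the pair $(Z,q^*(B-\frac12R))$ is log Fano. Let $Z'\subset Z_\reg$ be the big open set lying over $U$. The pull-back of $D$ to $Z'$ is twice an effective Cartier divisor, so $Z'\to U$ lifts to $\cU$. Over $U\setminus D$, this map is smooth and proper with fibre $\PP^1$.

\step{Step 3. End of proof.}
By Step~1, the pull-back of $\sE$ to $Z'$ is flat with finite monodromy. Hence the same holds for $\sE$ over $U\setminus D$, and $\sE$ is flat everywhere by continuity. Pass to the finite cover of $X$ that kills the monodromy. In a parallel frame, a section of $\sE$ is given by holomorphic functions which are locally bounded over $U$, since parallel frames extend to the orbifold charts. These functions are constant.
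\end{proof}

\subsection{The Cartan connection}\label{cartan}

Let $\fg$ be of symmetric type. Its normalizer $G_0\subset\GL(V)$ is the group of graded automorphisms of $\wh\fg$, and has Lie algebra $\fg$. Let $\wh G\subset\Aut(\wh\fg)$ be generated by $G_0$ and the inner automorphisms, and set $Q:=G_0\ltimes\exp\fg_1$. Then $S=\wh G/Q$ carries an invariant $G_0$-structure. Its connected components are $G_0^\circ$-structures, which we call \emph{standard}.

Any holomorphic $G_0$-structure $P$ on a complex manifold determines functorially a normal Cartan connection of type $(\wh G,Q)$. It lives on the first prolongation $\wh P$ of $P$, the bundle of horizontal subspaces with normalized torsion. See \cite{CSS} and \cite[\S\S1.5, 3.1 and 4.1]{CS}; the construction is the same in the holomorphic category. The \emph{adjoint tractor bundle} $\sA:=\wh P\times_Q\wh\fg$ inherits a holomorphic connection $\nabla$, and we use the following properties.

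\begin{enumerate}
\item[(T1)] There is a filtration $\sA^1\subset\sA^0\subset\sA$ with graded pieces $\Omega^1$, $\mathrm{ad}\,P$ and $T$. If $\xi$ is a section of $\sA^1$ and $v$ is a tangent vector, then $\nabla_v\xi$ lies in $\sA^0$ and its class in $\mathrm{ad}\,P$ is $[v,\xi]$.
\item[(T2)] The connection $\nabla$ is flat if and only if $P$ is locally isomorphic to the structure of $S$. A structure-preserving isomorphism between connected open subsets of $S$ is the restriction of an element of $\wh G$.
\item[(T3)] The Cartan connection identifies $\sA$ with $T_{\wh P}/Q$. If $P$ is algebraic, then so is $\wh P$, and hence $\sA$ is an algebraic vector bundle.
\end{enumerate}

A $G_0$-structure on $(X,\frac12D)$ is algebraic and extends to the charts of $\cU$. It therefore yields an algebraic vector bundle $\sA$ on $\cU$ with a holomorphic connection.

\subsection{Proof of Theorem~\ref{thmC}}

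Take a small $\Q$-factorialization of $X$ and run a minimal model program \cite[Cor.~1.3.3]{BCHM}. We obtain a birational map $\varphi\colon X\dashrightarrow X'$ whose inverse contracts no divisor, and a Mori fibre space $h\colon(X',\Delta')\to B$ with $\Delta'=\varphi_*\Delta$. Every prime divisor of $X'$ is a divisor of $X$, so $(X',\Delta')$ inherits a $G$-structure. Let $F$ be a general fibre of $h$. The pair $(F,\Delta'|_F)$ is log Fano, and any given big open subset of $X'$ meets the general $F$ in a big open subset.

\step{Step 1. The algebra $\fg$ is of symmetric type.}
The divisor $K_{X'}+\Delta'$ is negative on a general complete intersection curve of $F$. By Proposition~\ref{trace} we have $\tr\fg^{(1)}\ne0$. As $G\neq\GL(V)$, Lemma~\ref{algebra} shows that $\fg$ is of symmetric type. In particular all coefficients of $\Delta$ equal $\frac12$. We extend the structure group to $G_0$, and we let $\sA$ be the adjoint tractor bundle of $(X',\Delta')$.

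\step{Step 2. The base $B$ is a point.}
On a big open subset of $F$, the map $h$ is smooth and $F$ is transverse to $\Supp\Delta'$. So $\sA$ restricts to the orbifold of $(F,\Delta'|_F)$. A covector of $B$ at $h(F)$ pulls back to a section $\xi$ of $\sA^1$ along $F$, and $\xi$ is parallel by Proposition~\ref{flat}.

Fix a general point $x\in F$ and a frame of the structure at $x$, and view $T_xF$ as a subspace $W\subset\fg_{-1}$. By (T1), we have $[v,\xi]=0$ for all $v\in W$ and $\xi\in W^\perp\subset\fg_1$. If $\kappa$ is the Killing form and $a\in\fg$, then
$$\kappa([a,v],\xi)=\kappa(a,[v,\xi])=0.$$
Hence $W$ is $\fg$-invariant. It is non-zero, so $W=V$. Thus $B$ is a point and $(X',\Delta')$ is log Fano.

\step{Step 3. Uniformization of $(X',\Delta')$.}
By Proposition~\ref{flat}, the bundle $\sA$ is flat with finite monodromy. The local monodromy around a component of $\Delta'$ is the action of $t\mapsto-t$ on a fibre of $\sA$ over $t=0$. It has order exactly two, since it acts as a reflection on the quotient $T$. The cover $Y\to X'$ that kills the monodromy is therefore admissible, with $\Delta_Y=0$. In particular $Y$ is $\Q$-Fano. After a further quasi-étale cover, we may assume that $Y_\reg$ is simply connected.

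By (T2) there is a structure-preserving local biholomorphism $d\colon Y_\reg\to S$. Pull back by $d$ the vector fields on $S$ defined by $\wh\fg$. They extend to $Y$, and integrate to an action of the simply connected group with Lie algebra $\wh\fg$. This action preserves $Y_\reg$, and $d$ is equivariant. All orbits in $Y_\reg$ are open, so there is only one, and $d$ is a covering map. As $S$ is simply connected, $d$ is an isomorphism. Thus $Y_\reg$ is compact and $Y\simeq S$.

Over a big open set, $q\colon S\to X'$ is the universal cover of the orbifold of $(X',\Delta')$, so it is Galois. Since $G^\circ=G_0^\circ$, the pulled-back $G$-structure is a union of standard structures.

\step{Step 4. The map $\varphi$ is an isomorphism.}
Let $E\subset X$ be a prime divisor, and let $c\colon N\to X$ be a small connected orbifold chart at a general point of $E$. The $G_0$-structure of $N$ is flat, because it is flat on a dense open set. By (T2), we may identify $N$ with an open subset of $S$.

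On a small general ball in $N$, we can write $\varphi\circ c=q\circ\gamma$ for a structure-preserving biholomorphism $\gamma$ onto an open subset of $S$. By (T2) again, $\gamma$ extends to an automorphism of $S$. The equality of meromorphic maps $\varphi\circ c=q\circ\gamma$ then holds on all of $N$. As $q\circ\gamma$ is finite, $\varphi$ does not contract $E$.

So $\varphi$ is an isomorphism in codimension one. The finite quotient $X'$ of $S$ is $\Q$-factorial of Picard number one. An ample divisor on $X$ therefore has ample transform on $X'$, with the same section ring. Hence $\varphi$ is an isomorphism, and Theorem~\ref{thmC} follows. \qed

\section{A splitting theorem for reductive structures}

\subsection{Splitting the pair}

Let $(X,\Delta)$ be a pair with $T_X=\sF_1\oplus\sF_2$. We use the fact that this decomposition is induced by a product structure on a quasi-étale cover of $X$ in each of the following two cases:
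\begin{itemize}
\item both $\sF_i$ are foliations with algebraic leaves \cite[Theorem~C]{DGP};
\item $X$ is of Fano type \cite[Cor.~1.2]{Hor}.
\end{itemize}

\begin{lem}\label{product}
Let $(X,\Delta)$ satisfy Assumption~\ref{A1} or~\ref{A2}. Let $T_{X^\circ}=\bigoplus\sF_i$ be a decomposition whose projectors $p_i$ are bounded tensors. Then there is a quasi-étale cover $(Y,\Delta_Y)\simeq\prod(Y_i,\Delta_i)$ on which $\sF_i$ becomes $\mathrm{pr}_i^*T_{Y_i}$.
\end{lem}

\begin{proof}
By induction, using Remark~\ref{constancy} and Lemma~\ref{inherit}, we may assume that there are two summands. Near a general point of a component $D$ of $\Delta$, boundedness means that
$$dz_j(p_i\partial_1)=O(|z_1|^{\beta-1}),\qquad dz_1(p_i\partial_j)=O(|z_1|^{1-\beta})\qquad(j\ge2),$$
and that the other entries of $p_i$ are bounded. As $0<\beta<1$, the $p_i$ extend holomorphically and preserve the vector fields tangent to $D$. We get a decomposition $T_X=\sF_1\oplus\sF_2$. Moreover $T_D=(T_D\cap\sF_1)\oplus(T_D\cap\sF_2)$ at a general point of $D$, so one of the $\sF_i$ is tangent to $D$.

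Under Assumption~\ref{A1}, Höring's theorem applies. Under Assumption~\ref{A2}, consider the holomorphic tensor
$$\tau(u,v):=p_2[p_1u,p_1v].$$
For $j,k\ge2$, the field $\tau(\partial_j,\partial_k)$ is tangent to $D$, while $\tau(e_1,\partial_j)=z_1^{1-\beta}\tau(\partial_1,\partial_j)$. So $\tau$ is bounded, and defines a morphism $\Lambda^{[2]}T_{X,\Delta,\pi}\to T_{X,\Delta,\pi}$. These sheaves are semistable, of slopes $2\mu>\mu$, hence $\tau=0$. Thus $\sF_1$ is involutive, and likewise $\sF_2$. All non-zero torsion-free quotients of $T_X$ have positive degree, so $\sF_i$ is ample on a general complete intersection curve of large degree. Its leaves are algebraic by \cite{BM}, and the theorem of Druel, Guenancia and P\u{a}un applies.

In both cases we obtain a quasi-étale cover $Y=Y_1\times Y_2$. Each component of $\Delta_Y$ is tangent to the fibres of one projection, so it is pulled back from a factor. The resulting pairs $(Y_i,\Delta_i)$ are klt, being general slices of $(Y,\Delta_Y)$.
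\end{proof}

\subsection{Splitting the group}

\begin{thm}\label{splitting}
Let $(X,\Delta)$ satisfy Assumption~\ref{A1} or~\ref{A2}, and let $P$ be a $G$-structure on it, with $G$ reductive. There exist an admissible cover $f\colon(Y,\Delta_Y)\to(X,\Delta)$ and decompositions
$$(Y,\Delta_Y)\simeq\prod_{i\in I}(Y_i,\Delta_i),\qquad V=\bigoplus_{i\in I}V_i,\qquad G^\circ=\prod_{i\in I}G_i,\quad G_i\subset\GL(V_i),$$
such that $f^*P$ contains a product of $G_i$-structures $P_i$ on $(Y_i,\Delta_i)$. For each $i$, either $G_i=\GL(V_i)$, or $(Y_i,\Delta_i)$ is of type {\rm(S)} and $P_i$ is standard.
\end{thm}

\begin{proof}
Let $V=\bigoplus V_i$ be the isotypic decomposition under $G^\circ$.

\step{Step 1. Reduction to a product.}
The group $G$ permutes the $V_i$. Let $G'$ be the kernel of this action. A connected component of $P/G'$ is a finite étale cover of $X^\circ$, and it extends to a finite normal cover of $X$. We claim that this cover is admissible.

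If it ramifies over a component $D$ of $\Delta$, the element $\rho$ of Lemma~\ref{reflection} moves some $V_i$. Let $c:=\exp(-2\pi i\beta)$ and $0\neq v\in V_i$. From $(\rho-c)(\rho-1)=0$ we get
$$\rho^2v=(1+c)\rho v-cv.$$
The vectors $v$ and $\rho v$ lie in different isotypic components, whereas $\rho^2v$ lies in a single one. Hence $c=-1$. So $\beta=\frac12$ and $\rho^2=1$, which proves the claim.

On this cover there is a tautological $G'$-structure. It is bounded because $G/G'$ is finite. We may thus assume that $G$ preserves each $V_i$. The projectors of $V$ then define bounded tensors. By Lemma~\ref{product}, after a quasi-étale cover the pair is a product $\prod(Y_i,\Delta_i)$, and the frames of $P$ map $V_i$ to $T_{Y_i}$.

\step{Step 2. Structures on the slices.}
Fix $i$, and set $V':=\bigoplus_{j\ne i}V_j$ and $Y':=\prod_{j\neq i}Y_j$. Let $G_i^+$ and $G_i^-$ be the images of $G$ in $\GL(V_i)$ and $\GL(V')$. By Remark~\ref{constancy}, the images of $P$ in the two corresponding frame bundles are the pull-backs of a $G_i^+$-structure $P_i^+$ on $(Y_i,\Delta_i)$ and of a $G_i^-$-structure $P_i^-$ on the complementary factor.

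Let $H_i:=\ker(G\to G_i^-)$. This is a reductive subgroup of $\GL(V_i)$, normal in $G_i^+$. Fix a frame $u'\in P_i^-$ over a general point of $Y'$. The frames $u$ of $Y_i^\circ$ such that $u\oplus u'\in P$ form a holomorphic principal $H_i$-bundle over $Y_i^\circ$.

This bundle is bounded. Indeed, near a general point of a component of $\Delta_i$, the bundle $P$ contains frames $(e\cdot g)\oplus(u'\cdot g')$, with $g$ and $g'$ in compact subsets of $\GL(V_i)$ and $G_i^-$. It suffices to lift the second compact set to a compact subset of $G$, and to translate by the inverse of a lift of $g'$. So $(Y_i,\Delta_i)$ has an $H_i$-structure.

\step{Step 3. End of proof.}
By Lemma~\ref{inherit}, the divisor $K_{Y_i}+\Delta_i$ is negative on a general complete intersection curve for some polarization. Proposition~\ref{trace} gives $\tr\fh_i^{(1)}\neq0$, where $\fh_i:=\mathrm{Lie}\,H_i$. By Lemma~\ref{algebra}$(i)$, we have $\fh_i=\mathrm{Lie}\,G_i^+$, and this algebra is $\gl(V_i)$ or of symmetric type. From $\prod H_i\subset G\subset\prod G_i^+$ we deduce that $G^\circ=\prod G_i$, with $G_i:=(G_i^+)^\circ$.

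Whenever $G_i\neq\GL(V_i)$, apply Theorem~\ref{thmC} to $P_i^+$ and replace $(Y_i,\Delta_i)$ by its symmetric cover. The bundle $P$ is a union of connected components of $\prod P_i^+$, and each of these is a product of full frame bundles and standard structures.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}

\subsection{Schur powers}

The following lemma passes from tensors to reductive structures. The idea of retracting onto a closed orbit is the one behind Bogomolov's minimal reductive structure group \cite{Bog}.

\begin{lem}\label{schur}
If $(X,\Delta)$ is primitive, then $S^{[\lambda]}T_{X,\Delta,\pi}$ is indecomposable for every $\lambda$ and every adapted cover $\pi\colon Z\to X$.
\end{lem}

\begin{proof}
Suppose that this sheaf has a projector $p$ of rank $r$, with $0<r<\dim S^\lambda V$. The projectors of rank $r$ on $S^\lambda V$ form an affine $\GL(V)$-variety, which has no fixed point by Schur's lemma. Let $M$ be its symmetric product of order $\deg\pi$. As $\GL(V)$ is connected, $M$ has no fixed point either.

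For general $x\in X$, the values of $p$ at the points of $\pi^{-1}(x)$ define an $M$-valued tensor $\sigma$. It is bounded, since $p$ is holomorphic in the pulled-back cone frames. Invariant regular functions on $M$, evaluated on $\sigma$, are bounded functions and hence constant. So $\sigma$ takes values in a single fibre $M_0$ of $M\to M/\!/\GL(V)$.

This fibre contains a unique closed orbit $\GL(V)/G$. The group $G$ is reductive, and it is proper because $M$ has no fixed point. By Luna's slice theorem \cite[III.1]{Lun}, there is an equivariant morphism $M_0\to\GL(V)/G$. Its composition with $\sigma$ is bounded and defines a $G$-structure. This contradicts primitivity.
\end{proof}

\begin{thm}\label{algebraic}
Let $(X,\Delta)$ satisfy Assumption~\ref{A1} or~\ref{A2}. Then some admissible cover is a product of pairs, each of exactly one of the types {\rm(S)} and {\rm(P)}. Under Assumption~\ref{A2}, the Schur powers in {\rm(P)} are stable with respect to the induced polarizations.
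\end{thm}

\begin{proof}
We argue by induction on $n$. If the pair is primitive, it is of type (P) by Lemma~\ref{schur}. Otherwise, apply Theorem~\ref{splitting} to a $G$-structure with $G\neq\GL(V)$. If there is a single factor, it is of type (S). If there are several, the induction hypothesis applies to each of them by Lemma~\ref{inherit}, and we take the product of the resulting covers. A space of type (S) is not primitive, so the two types are exclusive.

Under Assumption~\ref{A2}, the tangent sheaves of the factors are polystable by Lemma~\ref{inherit}, and so are their Schur powers. An indecomposable polystable sheaf is stable.
\end{proof}

\subsection{Holonomy}\label{hol}

Let $\om$ be a conic Kähler metric, and fix a unitary frame at a point. Denote by $\Hol^\circ\subset\Hol\subset\mathrm U(n)$ the restricted and the full holonomy groups, and by $K$ the closure of $\Hol$. The Zariski closure $G$ of $K$ is reductive, and $G\cap\mathrm U(n)=K$.

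Parallel transport of the frame defines a parallel $\GL(V)/G$-valued tensor. It is holomorphic, because the Levi-Civita connection is the Chern connection. The corresponding principal bundle contains unitary frames over every point, so it is bounded. We call it the \emph{holonomy structure} of $\om$.

The fundamental group of $X^\circ$ can be infinite, so we still have to compare $K$ with $\Hol^\circ$.

\begin{lem}\label{holonomy}
Let $(X,\Delta)$ satisfy Assumption~\ref{A1} or~\ref{A2}. If $K$ is connected and acts irreducibly on $V$, then $\Hol^\circ=\Hol=K$.
\end{lem}

\begin{proof}
Suppose first that $\Ric\om=0$. Near a general point of any prime divisor, $\log(\om^n/\om_\beta^n)$ is bounded, and pluriharmonic off the divisor, hence pluriharmonic. The Chern connection of $\det T_X$ is then logarithmic on a big open set, with residues $-(1-\beta)$. As in Proposition~\ref{trace}, this gives $(K_X+\Delta)\cdot H^{n-1}=0$ for every ample $H$, which is false. Therefore $\Hol^\circ\not\subset\mathrm{SU}(n)$.

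By the local de Rham theorem, $\Hol^\circ$ is compact, and $V$ is the sum of a trivial module and of pairwise non-isomorphic irreducible ones \cite[Ch.~10]{Bes}. The connected group $K$ normalizes $\Hol^\circ$, so it preserves each summand. Hence $\Hol^\circ$, being non-trivial, is irreducible, and its centralizer in $\mathrm U(n)$ consists of scalars. As $\Hol^\circ$ is normal in the compact connected group $K$, we get $K\subset\Hol^\circ\cdot\,\mathrm U(1)$. Finally $\Hol^\circ\not\subset\mathrm{SU}(n)$ has a positive-dimensional centre, so it contains $\mathrm U(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
The decomposition and item $(i)$ follow from Theorem~\ref{algebraic} and Lemma~\ref{inherit}, together with \cite[Theorem~1.1]{XZ} in the K-semistable case.

Let $\om$ be a Kähler-Einstein metric. Since $f$ is crepant, $f^*\om$ is a Kähler-Einstein metric on $(Y,\Delta_Y)$. This pair is therefore K-polystable \cite{Ber}, and so are its factors \cite{Zhu}. By \cite[Theorem~1.6]{LXZ}, each factor has a Kähler-Einstein metric. The product of these metrics is Kähler-Einstein, so it differs from $f^*\om$ by an element of $\Aut^\circ(Y,\Delta_Y)$ \cite[Theorem~5.1]{BBEGZ}. This group is $\prod\Aut^\circ(Y_i,\Delta_i)$ by Blanchard's lemma. Hence $f^*\om=\sum\mathrm{pr}_i^*\om_i$, with $\om_i$ Kähler-Einstein.

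On a factor of type (S), the same uniqueness theorem shows that $\om_i$ is symmetric. On a factor of type (P), the holonomy structure of $\om_i$ has group $\GL(\dim Y_i,\C)$ by primitivity. Thus $K=\mathrm U(\dim Y_i)$, and Lemma~\ref{holonomy} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{proofB}

The argument only requires that $(X,\Delta)$ satisfy Assumption~\ref{A1} or~\ref{A2}. Let $U$ be the open set on which $\om$ is defined, and keep the notation of \S\ref{hol}. We apply Theorem~\ref{splitting} to the holonomy structure $P$ of $\om$.

\step{Step 1. The metric is a product.}
The bundle $\prod P_i$ is a connected component of $f^*P$, so it is preserved by parallel transport. It contains unitary frames because $G=K\cdot G^\circ$. In such a frame, the holonomy of $f^*\om$ lies in $G^\circ\cap\mathrm U(n)=K^\circ$. It is dense there, since it has finite index in a dense subgroup of $K$. The $V_i$ are pairwise non-isomorphic irreducible $K^\circ$-modules, hence orthogonal. It follows that $K^\circ=\prod K_i$, where $K_i:=G_i\cap\mathrm U(V_i)$ is connected and Zariski dense in $G_i$.

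The form $f^*\om$ is thus block diagonal. As it is closed, each block is locally independent of the other variables. The slices of the Zariski open set $f^{-1}(U)$ are connected, so $f^*\om=\sum\mathrm{pr}_i^*\om_i$, where $\om_i$ is a Kähler metric on $U_i:=\mathrm{pr}_i(f^{-1}(U))$. Restriction to a general slice shows that $\om_i$ is conic. Its holonomy is dense in $K_i$, hence equal to $K_i$ by Lemma~\ref{holonomy}. If $G_i=\GL(V_i)$, this is the full unitary group.

\step{Step 2. The symmetric factors.}
Assume that $Y_i=S$ is of type (S). The restricted holonomy group $K_i$ is irreducible and is not transitive on the unit sphere. By the theorem of Berger and Simons \cite{Sim}, the metric $\om_i$ is locally symmetric, and in particular real analytic. Its local model is a Hermitian symmetric space with the same isotropy representation as $S$. Up to scaling, this is $S$ itself or its non-compact dual $\Omega\subset S$.

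In both cases the holonomy structure of the model is standard. A local holomorphic isometry to the model therefore preserves the $G_0$-structure, and by (T2) it extends to an automorphism $\gamma$ of $S$.

In the non-compact case, analytic continuation would identify $\om_i$ with the complete metric of $\gamma^{-1}(\Omega)$ on the connected set $U_i\cap\gamma^{-1}(\Omega)$. But $U_i$ is connected and dense, so it contains a boundary point of $\gamma^{-1}(\Omega)$. The metric $\om_i$ is smooth at that point, which contradicts completeness. Hence the model is $S$, and by analytic continuation $\om_i$ is the pull-back by $\gamma$ of a symmetric metric. \qed

\begin{thebibliography}{BBEGZ19}

\bibitem[BK08]{BK} {\sc V.~Balaji and J.~Kollár}: \emph{Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 183--211.

\bibitem[Ber16]{Ber} {\sc R.~Berman}: \emph{K-polystability of $\Q$-Fano varieties admitting Kähler-Einstein metrics}, Invent. Math. \textbf{203} (2016), 973--1025.

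\bibitem[BBEGZ19]{BBEGZ} {\sc R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, and A.~Zeriahi}: \emph{Kähler-Einstein metrics and the Kähler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019), 27--89.

\bibitem[Bes87]{Bes} {\sc A.~Besse}: \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BCHM10]{BCHM} {\sc C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan}: \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BiM10]{BiM} {\sc I.~Biswas and B.~McKay}: \emph{Holomorphic Cartan geometries, Calabi-Yau manifolds and rational curves}, arXiv:1009.5801.

\bibitem[Bog94]{Bog} {\sc F.~Bogomolov}: \emph{Stable vector bundles on projective surfaces}, Mat. Sb. \textbf{185} (1994), no.~4, 3--26.

\bibitem[BM16]{BM} {\sc F.~Bogomolov and M.~McQuillan}: \emph{Rational curves on foliated varieties}, Foliation theory in algebraic geometry, Springer, 2016, 21--51.

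\bibitem[Bra21]{Bra} {\sc L.~Braun}: \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. \textbf{226} (2021), 845--896.

\bibitem[\v{C}S09]{CS} {\sc A.~\v{C}ap and J.~Slovák}: \emph{Parabolic geometries I}, Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[\v{C}SS97]{CSS} {\sc A.~\v{C}ap, J.~Slovák, and V.~Sou\v{c}ek}: \emph{Invariant operators on manifolds with almost Hermitian symmetric structures II. Normal Cartan connections}, Acta Math. Univ. Comenian. \textbf{66} (1997), 203--220.

\bibitem[Dai26a]{Dai1} {\sc L.~Dailly}: \emph{Stability properties of adapted tangent sheaves on Kähler-Einstein log Fano pairs}, arXiv:2601.19608.

\bibitem[Dai26b]{Dai2} {\sc L.~Dailly}: \emph{Klt varieties with semipositive anticanonical bundle: symmetric tensors, holonomy and structure}, arXiv:2610.37002.

\bibitem[DGP24]{DGP} {\sc S.~Druel, H.~Guenancia, and M.~P\u{a}un}: \emph{A decomposition theorem for $\Q$-Fano Kähler-Einstein varieties}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024), 93--118; arXiv:2008.05352.

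\bibitem[GrP25]{GrP} {\sc P.~Graf and A.~Patel}: \emph{Slope zero tensors, uniformizing variations of Hodge structure and quotients of tube domains}, arXiv:2510.15039.

\bibitem[GGK19]{GGK} {\sc D.~Greb, H.~Guenancia, and S.~Kebekus}: \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. \textbf{23} (2019), 2051--2124.

\bibitem[GP16]{GP} {\sc H.~Guenancia and M.~P\u{a}un}: \emph{Conic singularities metrics with prescribed Ricci curvature: general cone angles along normal crossing divisors}, J. Differential Geom. \textbf{103} (2016), 15--57.

\bibitem[Hör26]{Hor} {\sc A.~Höring}: \emph{Fano varieties with split tangent sheaf}, arXiv:2602.15427.

\bibitem[HL10]{HL} {\sc D.~Huybrechts and M.~Lehn}: \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[HM97]{HM} {\sc J.-M.~Hwang and N.~Mok}: \emph{Uniruled projective manifolds with irreducible reductive $G$-structures}, J. Reine Angew. Math. \textbf{490} (1997), 55--64.

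\bibitem[JLR25]{JLR} {\sc E.~Jovinelly, B.~Lehmann, and E.~Riedl}: \emph{Free curves and fundamental groups}, arXiv:2510.27031.

\bibitem[KN64]{KNa} {\sc S.~Kobayashi and T.~Nagano}: \emph{On filtered Lie algebras and geometric structures I--III}, J. Math. Mech. \textbf{13} (1964) and \textbf{14} (1965).

\bibitem[KO81]{KO} {\sc S.~Kobayashi and T.~Ochiai}: \emph{Holomorphic structures modeled after compact Hermitian symmetric spaces}, Manifolds and Lie groups, Progr. Math. 14, Birkhäuser, 1981.

\bibitem[KM98]{KM} {\sc J.~Kollár and S.~Mori}: \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LXZ22]{LXZ} {\sc Y.~Liu, C.~Xu, and Z.~Zhuang}: \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022), 507--566.

\bibitem[Lun73]{Lun} {\sc D.~Luna}: \emph{Slices étales}, Mém. Soc. Math. France \textbf{33} (1973), 81--105.

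\bibitem[MS99]{MS} {\sc S.~Merkulov and L.~Schwachhöfer}: \emph{Classification of irreducible holonomies of torsion-free affine connections}, Ann. of Math. \textbf{150} (1999), 77--149.

\bibitem[Ou23]{Ou} {\sc W.~Ou}: \emph{On generic nefness of tangent sheaves}, Math. Z. \textbf{304} (2023).

\bibitem[Sim62]{Sim} {\sc J.~Simons}: \emph{On the transitivity of holonomy systems}, Ann. of Math. \textbf{76} (1962), 213--234.

\bibitem[XZ26]{XZ} {\sc C.~Xu and Z.~Zhuang}: \emph{Polystability of the tangent sheaf of K-semistable Fano varieties}, arXiv:2612.20209.

\bibitem[Xu26]{Xu} {\sc Z.~Xu}: \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\bibitem[Zhu20]{Zhu} {\sc Z.~Zhuang}: \emph{Product theorem for K-stability}, Adv. Math. \textbf{371} (2020), 107250.

\end{thebibliography}

\end{document}
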